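# Behrend's conjecture holds exactly away from the torsion primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Behrend conjectured in 1995 that the canonical (Harder–Narasimhan) parabolic subgroup of a reductive group scheme on a curve has no infinitesimal deformations. We decide this for every root system and every characteristic p: the conjecture holds if and only if p is not a torsion prime of the root system. The same condition is necessary and sufficient for semistability of principal bundles to be preserved by all field extensions. For E₈ both statements hold for p ≥ 7 and fail for p = 2, 3, 5. They were previously known for p > 31.

## 1. Introduction

Curves are smooth, projective and geometrically connected, and reductive groups are connected.

Let 𝒢 be a reductive group scheme on a curve C over a field K. The *degree* of a parabolic subgroup scheme is the degree of its Lie algebra bundle. One calls 𝒢 *semistable* if all these degrees are ≤ 0. Behrend [Be] proved that over the algebraic closure K̄ there is a unique *canonical* parabolic 𝒫. It is the whole group in the semistable case, and has positive degree otherwise. He conjectured [Be, Conjecture 7.6] that

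$$H^0(C_{\bar K},\ \operatorname{Lie}\mathcal G/\operatorname{Lie}\mathcal P)=0.\tag{B}$$

### Previous results

Statement (B) holds in characteristic zero. Improving on Biswas and Holla [BHo], Heinloth [He, Theorem 1] proved it in the following cases:

- types A and C, for all p;
- types B, D and G₂, for p ≠ 2;
- F₄ and E₆ for p > 7, E₇ for p > 13, and E₈ for p > 31.

In characteristic 2, Heinloth gave a counterexample for G₂, and Pauly [Pa] gave counterexamples for SO(n), n ≥ 7. They also constructed G₂- and SO(7)-bundles whose canonical reductions are not defined over the ground field. To my knowledge these are the best previous results. They leave 25 pairs (exceptional type, p) undecided, and contain no counterexample in odd characteristic.

### New results

The *torsion primes* of a root system [St] are those of its irreducible components:

| Type | Torsion primes |
|---|---|
| Aₙ, Cₙ | none |
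| Bₙ (n ≥ 3), Dₙ (n ≥ 4), G₂ | 2 |
| F₄, E₆, E₇ | 2, 3 |
| E₈ | 2, 3, 5 |

By a torsion prime of a group we always mean one of its root system.

**Theorem 1.** Let 𝒢 be a reductive group scheme on a curve over any field K whose characteristic is not a torsion prime of 𝒢. Then:

(a) statement (B) holds;

(b) the canonical parabolic of $\mathcal G_{\bar K}$ is defined over K;

(c) for every field extension K′/K, 𝒢 is semistable if and only if $\mathcal G_{K'}$ is.

For principal bundles we prove the vanishing over varieties of any dimension (Theorem 4.2).

**Theorem 2.** Let G be a reductive group over an algebraically closed field k whose characteristic is a torsion prime of G. Let C be any curve of genus g ≥ 2 over k. Then:

(a) some G-bundle on C violates (B);

(b) for some finitely generated extension K/k, there is a semistable G-bundle on $C_K$ that is not semistable over K̄.

Thus the conjecture is true in 16 of the 25 remaining cases and false in the other 9. Our examples in characteristic 2 are versions of those of Heinloth and Pauly, extended to larger groups. Those in characteristics 3 and 5 are new.

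**Corollary 3.** Let G be reductive over an algebraically closed field of characteristic p, and let C have genus at least 2. The following are equivalent.

1. p is not a torsion prime of G.
2. Statement (B) holds for all G-bundles on C.
3. For each Harder–Narasimhan type, the stack of canonical reductions of that type maps isomorphically onto the corresponding stratum of $\mathrm{Bun}_G(C)$.
4. For every Levi subgroup of G, including G, semistability of bundles on curves is preserved by all field extensions.

Indeed, the two theorems give 1 ⇔ 2 and 1 ⇔ 4, and 2 ⇔ 3 is in [Sc, §2.4]. Condition 4 is the standing hypothesis (∗) under which Gurjar and Nitsure [GN] construct Harder–Narasimhan stacks in all dimensions.

### Method

Biswas and Hurtubise [BHu] prove the analogue of Theorem 1(c) for ℂ/ℝ and pseudo-real bundles. They work with parabolic subgroup schemes of Ad(E), where a canonically constructed parabolic is automatically Galois invariant. This principle goes back to Harder–Narasimhan and Behrend.

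We apply it over the function field of the curve, to a parabolic attached to a hypothetical infinitesimal deformation. Away from the torsion primes, this parabolic exists over the *separable* closure. It therefore descends, and the degree argument of Ramanan and Ramanathan [RR] gives a contradiction. The earlier bounds for F₄ and Eₙ came from proving that certain associated vector bundles are semistable, which we do not need. Related rationality results for instability parabolics are in [RR] and [Mc].

The counterexamples were suggested by the parametrization of algebras of rank at most 5 by prehomogeneous vector spaces [WY], applied to the Frobenius cover of C.

## 2. Conventions

From now on k is algebraically closed of characteristic p ≥ 0. Parabolic subgroups are smooth. If E is an H-bundle and V is an H-module or a character, E(V) denotes the associated vector bundle.

Let H be reductive over k, with maximal central torus Z. We consider H-bundles on two kinds of base:

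- a curve over an extension field of k;
- a *big* open subset (one with complement of codimension ≥ 2) of a smooth connected polarized projective k-variety.

In the second case, degrees are taken with respect to the polarization, and reductions need only be defined on a big open subset.

Parabolic subgroup schemes of Ad(E) correspond to reductions $E_Q$ to standard parabolics Q ⊂ H. So E is semistable when deg $E_Q(\mathfrak q)$ ≤ 0 for all reductions defined over the given ground field. This depends only on the induced bundle for the adjoint group.

The *slope* of E is the element μ ∈ $X_*(Z)_{\mathbb Q}$ with ⟨χ, μ⟩ = deg E(χ) for all characters χ of H. If Z acts on V by a character χ, then the vector bundle E(V) has slope ⟨χ, μ⟩.

A character of a parabolic Q is *dominant* if it is dominant for a Borel subgroup of Q, whose roots we take to be positive. If E is semistable and ψ is dominant, then every reduction $E_Q$ satisfies

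$$\deg E_Q(\psi)\le\langle\psi,\mu\rangle.\tag{1}$$

Indeed, ψ is the sum of a rational character of H and a nonnegative rational combination of the characters det 𝔮′, where Q′ runs over the maximal parabolics containing Q.

The determinant of a Q-stable subspace of an H-module is a dominant character, since it is the weight of a Borel-stable line in an exterior power.

Let P ⊂ G be a parabolic with Levi quotient L. A reduction $E_P$ is *canonical* if the induced L-bundle is semistable and its slope μ satisfies ⟨α, μ⟩ > 0 for each simple root α outside L. On a curve over an algebraically closed field, a canonical reduction to a standard parabolic exists and is unique. It corresponds to Behrend's canonical parabolic ([Be], [He, §1], [Sc]).

Semistability is preserved by extensions of algebraically closed fields, since a destabilizing parabolic can be spread out and specialized. Hence so are canonical reductions.

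## 3. Vanishing by Galois descent

In this section L is reductive over k. Its maximal central torus Z acts on the L-module V by a nontrivial character χ.

**Definition.** A *certificate* is a triple (Q, W, f) defined over k, where:

- Q ⊂ L is a parabolic subgroup, possibly L itself;
- W ⊂ V is a reduced closed Q-stable subscheme;
- f is a homogeneous polynomial of positive degree with f(qw) = ψ(q)f(w) on W, for a dominant character ψ of Q.

Let Ω ⊃ k be a separably closed field. A parabolic R ⊂ $L_\Omega$ *detects* v ∈ V(Ω) if there are a certificate and an element l ∈ L(Ω) such that

$$R=lQ_\Omega l^{-1},\qquad l^{-1}v\in W(\Omega),\qquad f(l^{-1}v)\ne0 .$$

We say that V *has canonical flags* if, for every such Ω, one can assign to each nonzero v ∈ V(Ω) a parabolic R(v) detecting it, equivariantly for L(Ω) and for Aut(Ω/k).

Note that Ω is not assumed perfect.

**Proposition 3.1.** Suppose V has canonical flags. Let E be a semistable L-bundle of slope μ on a big open subset of a smooth connected projective k-variety X. If E(V) has a nonzero section, then ⟨χ, μ⟩ ≥ 0.

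*Proof.* Let s be such a section and let Ω be a separable closure of k(X). As L is smooth, the generic fibre of E has an Ω-point e. Write s = [e, v] there, with 0 ≠ v ∈ V(Ω).

The point e identifies $L_\Omega$ with $\mathrm{Ad}(E)_\Omega$, and carries R(v) to a parabolic ℛ of $\mathrm{Ad}(E)_\Omega$. By L(Ω)-equivariance, ℛ does not depend on e. For σ ∈ Gal(Ω/k(X)) we have s = [σe, σv] and R(σv) = σR(v). Hence σℛ = ℛ.

Change e so that R(v) = $Q_\Omega$, v ∈ W(Ω) and f(v) ≠ 0, for a certificate (Q, W, f). Since Q is its own normalizer, the point eQ of E/Q is Galois invariant, so it is defined over k(X). By properness of L/Q it extends to a reduction $E_Q$ on a big open subset.

View s as a Q-equivariant morphism $E_Q\to V$. It maps the geometric generic fibre into W. Since $E_Q$ is integral and W is closed, it maps all of $E_Q$ into W. So f ∘ s is a nonzero regular section of the line bundle $E_Q(\psi)$.

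Homogeneity of f gives $\psi|_Z=(\deg f)\chi$. By (1),

$$0\le\deg E_Q(\psi)\le\langle\psi,\mu\rangle=(\deg f)\langle\chi,\mu\rangle.\qquad\blacksquare$$

**Lemma 3.2.** If L has finitely many orbits on V and all its orbit maps are separable, then V has canonical flags.

*Proof.* Let 0 ≠ x ∈ V(k). Since χ is nontrivial, 0 lies in the closure of Lx. Fix a Weyl-invariant rational inner product on cocharacters, and let λ be Kempf's optimal cocharacter for x. Let V = ⊕Vᵢ be its weight decomposition, and let m > 0 be the lowest weight occurring in x. We use two results valid in all characteristics.

- The parabolic P(λ) contains every element of L(k) fixing x [Ke, Theorem 3.4 and Corollary 3.5].
- There is a homogeneous polynomial f of positive degree on $V_{\ge m}/V_{>m}$ that is nonzero at x and semi-invariant under P(λ). Its character is a positive multiple of the dual of λ [RR, Proposition 1.12].

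Thus $(P(\lambda),V_{\ge m},f)$ is a certificate. The stabilizer scheme of x is smooth, by separability, so it is contained in P(λ) as a subgroup scheme.

Choose representatives xⱼ ∈ V(k) of the nonzero orbits, and let Qⱼ be their parabolics. These finitely many locally closed orbits cover the scheme V ∖ {0}. So any nonzero v ∈ V(Ω) is an Ω-point of exactly one Lxⱼ. The map L → Lxⱼ is smooth and surjective, and Ω is separably closed. Hence v = lxⱼ for some l ∈ L(Ω).

Put R(v) = lQⱼl⁻¹. This is independent of l, because Qⱼ contains the stabilizer of xⱼ. Both equivariance properties follow. ∎

**Lemma 3.3.** The following modules, and their twists by characters, have canonical flags.

1. Hom(U, U′), under GL(U) × GL(U′).
2. Symmetric bilinear forms on U, under GL(U).
3. Hom(U, S) with (S, ω) symplectic, under GL(U) × GSp(S).
4. If p ≠ 2, symmetric trilinear forms on a plane U, under GL(U).

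The group may also have further factors acting by scalars.

*Proof.* In each case R(v) will be the stabilizer of flags that are defined over Ω and depend equivariantly on v. An element of L(Ω) moves these to flags defined over k, for which we give W and f. We compute ψ additively, modulo characters of L. It will be a sum of determinants of Q-stable subspaces, hence dominant.

(1) Use N = ker v and I = im v. Take W = Hom(U/N, I) and f = det. Then ψ = det N + det I.

(2) Use the radical N of v. Let W consist of the symmetric forms on U/N, and let f be the Gram determinant. Then ψ = 2 det N.

(3) Let N = ker v, let N′ ⊃ N be the radical of the pulled-back form $v^*\omega$, and let I = v(N′). The subspace I is isotropic. Use the flags N ⊂ N′ and I, and put

$$W=\{w:\ w(N)=0,\ w(N')\subset I,\ w(U)\subset I^\perp\},$$

$$f(w)=\det(w\colon N'/N\to I)\cdot\det\big(w^*\omega\text{ on }U/N'\big).$$

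Then f has positive degree, f(v) ≠ 0, and ψ = det N + det N′ + det I.

(4) Let $b_v$ be the polar form of the quadratic form u ↦ det v(u, ·, ·). The map $v\mapsto b_v$ is homogeneous, and equivariant up to a character. If $b_v\ne0$, use the parabolic that (2) assigns to $b_v$, and pull back its certificate.

Suppose $b_v=0$. As p ≠ 2, the quadratic form vanishes. Let a, b, c, d be the values of v on e₁³, e₁²e₂, e₁e₂², e₂³. The quadratic form is

$$(ac-b^2)x^2+(ad-bc)xy+(bd-c^2)y^2 .$$

Its coefficients are the 2 × 2 minors of the linear map u ↦ v(u, ·, ·), which therefore has rank one. Use its kernel N. Let W be the line of trilinear forms on U/N, and let f be a coordinate on W. Then ψ = 3 det N. ∎

## 4. Proof of Theorem 1

Let L ⊂ G be a Levi subgroup with maximal central torus Z. Write $\mathfrak g=\bigoplus_\chi\mathfrak g_\chi$ for the decomposition into Z-weight spaces. Then $\mathfrak g_0=\mathfrak l$.

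**Proposition 4.1.** Let G be simple and adjoint, and suppose p is not a torsion prime of G. Then each L-module $V=\mathfrak g_\chi$ with χ ≠ 0 has canonical flags.

*Proof.* Suppose first that p is zero or very good for G. Then G has finitely many nilpotent orbits in 𝔤, and $T_x(Gx)=[\mathfrak g,x]$ for each nilpotent x ([Ri], [J2, §2]).

We use Richardson's tangent space argument. Every x ∈ V is nilpotent, since 0 lies in the closure of Zx. Comparing Z-weights gives

$$T_x(Gx\cap V)\subset[\mathfrak g,x]\cap V=[\mathfrak l,x]\subset T_x(Lx)\subset T_x(Gx\cap V).$$

So all these spaces are equal. Hence L → Lx is separable, and Lx is open in Gx ∩ V. As this holds for every x, each of the finitely many sets Gx ∩ V is a finite union of L-orbits. Lemma 3.2 applies.

A prime that is neither very good nor torsion occurs only in type A, in type C with p = 2, or in type G₂ with p = 3. Here B₂ = C₂ and D₃ = A₃.

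In types A and C we may work with GLₙ and GSp₂ₙ. Their centre $\mathbb G_m$ acts trivially on V, and the quotient by it is surjective on Ω-points of Levi subgroups.

For GLₙ, every V is as in Lemma 3.3(1). For GSp₂ₙ we have L = ∏GL(Uᵢ) × GSp(S), where GSp(0) means $\mathbb G_m$. In every characteristic, 𝔰𝔭₂ₙ is the space of symmetric bilinear forms on the standard module, up to a twist. So, up to twists and replacing Uᵢ by its dual, V is one of the following:

- Hom(Uᵢ, Uⱼ) with i ≠ j;
- the symmetric bilinear forms on Uᵢ;
- Hom(Uᵢ, S).

These are cases (1)–(3) of Lemma 3.3.

In type G₂, a proper Levi subgroup is a torus or GL₂. If dim V = 1, take R(v) = L. If dim V = 2, then V is a twist of the standard module, and Lemma 3.3(1) applies. The only other modules are the two of dimension four obtained by deleting the long simple root. The longest Weyl element exchanges them. One of them is a twist of the symmetric trilinear forms, by Lemma 5.1 below, whose proof is independent of this section. So Lemma 3.3(4) applies. ∎

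**Theorem 4.2.** Let G be reductive over k, and suppose p is not a torsion prime of G. Let $E_P$ be a canonical reduction of a G-bundle, defined on a big open subset X° of a smooth connected polarized projective variety. Then

$$H^0(X^\circ,E_P(\mathfrak g/\mathfrak p))=0.$$

*Proof.* Passing to the simple factors of the adjoint group preserves the hypotheses and splits 𝔤/𝔭 into a direct sum. So assume G is simple and adjoint.

Let $E_L$ be the Levi bundle and μ its slope. Filter 𝔤/𝔭 by the sum of the coefficients of the simple roots outside L. This filtration is P-stable, and the unipotent radical acts trivially on its graded pieces. These pieces are sums of modules $\mathfrak g_\chi$ with ⟨χ, μ⟩ < 0. By Propositions 4.1 and 3.1, none of the bundles $E_L(\mathfrak g_\chi)$ has a nonzero section. ∎

*Proof of Theorem 1.* (a) Work over K̄. The group 𝒢 becomes an inner form on a finite separable cover of C, and canonical parabolics are compatible with such covers ([Be, Corollary 7.4], [He, §1]). Pullback is injective on sections, and Lie 𝒢/Lie 𝒫 depends only on the adjoint group. So we may assume 𝒢 = Ad(E) for a principal bundle E. Theorem 4.2 applies.

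(b) The parabolic subgroup schemes of 𝒢 are the sections of a smooth projective C-scheme. They are therefore parametrized by a K-scheme locally of finite type, whose tangent space at 𝒫 is the space in (B). By (a), this scheme is unramified at the point underlying 𝒫, so the residue field is separable over K. By uniqueness, 𝒫 is fixed by Aut(K̄/K), so the residue field is also purely inseparable over K. It therefore equals K.

(c) Semistability over K′ clearly implies semistability over K. Conversely, if 𝒢 is semistable, then (b) forces $\mathcal P=\mathcal G_{\bar K}$. So 𝒢 is semistable over K̄, hence over an algebraic closure of K′, hence over K′. ∎

## 5. Six basic counterexamples

Let M be a simply connected simple group from the table below, and let α be the indicated long simple root in Bourbaki's numbering. Let P and L be the maximal parabolic and Levi subgroup obtained by deleting α. Let V ⊂ 𝔪 = Lie M be the sum of the root spaces whose roots have α-coefficient −1.

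| M | p | α | dim U₁, dim U₂, … | V |
|---|---|---|---|---|
| G₂ | 2 | α₂ | 2 | Hom(Sym³U₁, det U₁) |
| B₃ | 2 | α₂ | 2, 2 | Hom(Sym²U₁, U₂) |
| D₄ | 2 | α₂ | 2, 2, 2 | Hom(U₁ ⊗ U₃, U₂) |
| F₄ | 3 | α₂ | 3, 2 | Hom(Sym²U₁, U₂) |
| E₆ | 3 | α₄ | 3, 2, 3 | Hom(U₁ ⊗ U₃, U₂) |
| E₈ | 5 | α₅ | 5, 4 | Hom(Λ²U₁, U₂) |

Here Sym denotes the quotient of the tensor power. The Dynkin diagrams show two things.

- **(T1)** If p is a torsion prime of G, then G has a Levi subgroup whose root system appears in the table with that p.
- **(T2)** In each row, p is not a torsion prime of any proper Levi subgroup of M.

**Lemma 5.1.** In any characteristic there is an isomorphism

$$L\cong\Big\{((g_i),t)\in\prod_i GL(U_i)\times\mathbb G_m:\ \det g_i=t^{e_i}\Big\}$$

under which V is the module in the table. All eᵢ equal 1, except that (e₁, e₂) = (2, 3) for E₈.

*Proof.* Since M is simply connected, $L=\prod SL(U_i)\rtimes\alpha^\vee(\mathbb G_m)$. Each factor has one simple root βᵢ adjacent to α. Choose the identifications so that βᵢ is the last simple root for U₁ and U₃, and the first for U₂. The exception is E₈, where we take β₁ to be the third of the four simple roots.

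Since α is long, $\langle\beta_i,\alpha^\vee\rangle=-1$. So $\alpha^\vee(t)$ acts on SL(Uᵢ) as conjugation by dᵢ(t) = diag(1, …, 1, t, …, t), with eᵢ entries equal to t. Sending $\alpha^\vee(t)$ to ((dᵢ(t)), t) gives the isomorphism.

Each module in the table is a Weyl module for L. Indeed, up to a character it is an external tensor product of duals of symmetric powers and minuscule modules. Its highest weight agrees with −α on the simple coroots of L. Its value on $\alpha^\vee$ is −2, by the formula for dᵢ(t). So its highest weight is −α.

The line $\mathfrak m_{-\alpha}$ is a highest weight line of V, and we claim that it generates V. In the simply laced cases, the weights of V form one orbit under the Weyl group of L. In the other three cases they form two orbits, those of −α and −α − β₁. The bracket $[\mathfrak m_{-\beta_1},\mathfrak m_{-\alpha}]$ has Chevalley structure constant ±1, because α − β₁ is not a root. This proves the claim.

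Hence V is a quotient of the Weyl module [J1, II.2.13]. Both have dimension 4, 6, 8, 12, 18, 40 in the six respective cases, so they are isomorphic. ∎

**Proposition 5.2.** Let (M, p) be as in the table, and let C have genus g ≥ 2. There is a semistable L-bundle $E_L$ on C such that $E_L(V)$ has slope −(g − 1)/p and has a nonzero section s.

*Proof.* Let F: C → C be the absolute Frobenius. Put

$$\mathcal A=F_*\mathcal O_C,\qquad\mathcal B=\mathcal A/\mathcal O_C.$$

For any line bundle ξ, the rank p bundle $F_*\xi$ is stable [LP, Proposition 1.2]. By Riemann–Roch its slope is (deg ξ + (p − 1)(g − 1))/p. The bundle ℬ has rank p − 1 and slope g − 1, and is semistable ([Ra]; see also [Jo]). Also det 𝒜 ≅ det ℬ.

By Lemma 5.1, an L-bundle consists of vector bundles 𝒰ᵢ, a line bundle N, and isomorphisms $\det\mathcal U_i\cong N^{e_i}$. It is semistable if all the 𝒰ᵢ are.

*Type G₂.* Take 𝒰₁ = 𝒜, so that det 𝒰₁ = ℬ. Let s be multiplication Sym³𝒜 → 𝒜 followed by the projection to ℬ. The slope is (1 − 3/2)(g − 1).

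*Types B₃ and D₄.* Take all 𝒰ᵢ = 𝒜, and let s be multiplication. The slope is (1/2 − 1)(g − 1).

*Types F₄ and E₆.* Take 𝒰₁ = 𝒜 and 𝒰₂ = ℬ, and for E₆ also 𝒰₃ = 𝒜. Let s be multiplication followed by the projection to ℬ. The slope is (1 − 4/3)(g − 1).

In these five cases the determinants agree, and s is a surjective map of bundles, hence nonzero.

*Type E₈.* Choose a line bundle ξ with $\xi^2\otimes\omega_C\cong\mathcal O_C$. For a local generator e of ξ, consider the Wronskian

$$(ae,\,be)\longmapsto(a\,db-b\,da)\,e^2 .$$

It is independent of e, alternating, and bilinear over fifth powers. It therefore defines a map of vector bundles

$$\Lambda^2F_*\xi\longrightarrow F_*(\xi^2\otimes\omega_C)\cong\mathcal A .$$

Let x be a local coordinate. The pairs (e, xe) and (e, x²e) map to dx·e² and 2x dx·e². These are linearly independent over k(C)⁵. So the image has rank at least two, and the composite $s\colon\Lambda^2F_*\xi\to\mathcal B$ is nonzero.

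Since deg ξ = 1 − g, the bundle $F_*\xi$ has slope 3(g − 1)/5. So $\mathcal Hom(\Lambda^2F_*\xi,\mathcal B)$ has slope (1 − 6/5)(g − 1).

It remains to arrange the determinants. Put $D_1=\det F_*\xi$ and $D_2=\det\mathcal B$, and set

$$J=D_1^3D_2^{-2},\qquad N=D_1^8D_2^{-5},\qquad\mathcal U_1=(F_*\xi)\otimes J,\qquad\mathcal U_2=\mathcal B\otimes J^2 .$$

Then det 𝒰₁ = N² and det 𝒰₂ = N³. The twist by J does not change the Hom bundle. ∎

Let $E_P$ and E be the P-bundle and M-bundle induced from $E_L$. The slope μ of $E_L$ satisfies ⟨α, μ⟩ = (g − 1)/p > 0. So $E_P$ is the canonical reduction of E.

The L-module V embeds in 𝔪/𝔭. Hence s is an element of H⁰(C, ad E) with nonzero image in $H^0(C,E_P(\mathfrak m/\mathfrak p))$. This disproves (B) for the six pairs (M, p).

## 6. Proof of Theorem 2

We first twist E by a generic torsor under its automorphism group scheme. This extends Heinloth's use of an α₂-torsor for G₂ [He].

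**Proposition 6.1.** For each of the six bundles E, there are a finitely generated extension K/k and a semistable M-bundle E′ on $C_K$ that becomes isomorphic to E over K̄.

*Proof.* Let Γ be the automorphism group scheme of E. It is affine of finite type over k, with Lie algebra H⁰(C, ad E). Embed Γ in some GLₙ. Let K be the function field of GLₙ/Γ, and let Y be the generic fibre of GLₙ → GLₙ/Γ.

Then Y is an fppf Γ-torsor over K. It is a *reduced* scheme, because its local rings are local rings of GLₙ. By fppf descent, $E'=(Y\times_kE)/\Gamma$ is an M-bundle on $C_K$. It becomes isomorphic to E over Y, and hence over K̄.

*Step 1: the canonical reduction of $E'_{\bar K}$ is not defined over K.*

Let Σ be the k-scheme of sections of E/P → C, and let σ₀ ∈ Σ(k) be the canonical reduction. The group Γ acts on Σ. A reduction of E′ to P over K gives a k-morphism φ: Y → Σ satisfying φ(yγ) = γ⁻¹φ(y).

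Suppose this reduction is canonical over K̄. By uniqueness, φ sends every geometric point of Y to σ₀. Since Y is reduced, φ is the constant morphism with value σ₀.

Take y ∈ Y(K̄) and γ = 1 + εs ∈ Γ(k[ε]), where ε² = 0. Equivariance shows that γ fixes σ₀. But the differential of the orbit map at σ₀ is the projection

$$H^0(C,\operatorname{ad}E)\to H^0(C,E_P(\mathfrak m/\mathfrak p)),$$

and this does not kill s. This is a contradiction.

*Step 2: E′ is semistable over K.*

Suppose it is not. The degrees of subbundles of ad E′ are bounded above. Among the reductions $E'_Q$ to standard parabolics defined over K, choose one that maximizes deg $E'_Q(\mathfrak q)$. Among those, choose one with dim Q maximal. The degree is positive, so Q ≠ M.

The Levi bundle of $E'_Q$ is semistable over K. Otherwise it would have a parabolic of some degree d > 0, whose preimage would have degree deg $E'_Q(\mathfrak q)$ + d. By (T2) and Theorem 1(c), the Levi bundle remains semistable over K̄. Let μ′ be its slope.

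Let β be a simple root outside the Levi subgroup of Q, and let $Q_\beta\supset Q$ be the parabolic obtained by adjoining β. Our choice of Q gives deg $E'_Q(\mathfrak q_\beta/\mathfrak q)<0$. Each root of $\mathfrak q_\beta/\mathfrak q$ pairs with μ′ to give a negative integer times ⟨β, μ′⟩. Hence ⟨β, μ′⟩ > 0.

So $E'_Q$ is canonical over K̄, contradicting Step 1. ∎

To pass to larger groups we need the following fact over fields that may be imperfect, so we include a proof.

**Lemma 6.2.** Let H be a Levi subgroup of a reductive k-group G, and let K ⊃ k be any field. Let $E_H$ be a semistable H-bundle on $C_K$ whose slope is central in G. Then the induced bundle $E_G$ is semistable.

*Proof.* Choose a cocharacter ν with centralizer H. It acts on $E_G$ by automorphisms and gives a grading $\operatorname{ad}E_G=\bigoplus\mathcal E_i$.

Let 𝒫 ⊂ Ad($E_G$) be a parabolic, corresponding to a section of $E_H\times^H(G/P_1)$ for some parabolic P₁ ⊂ G. At the generic point of $C_K$, take the limit of this section under ν(t) as t → 0, and extend the limit over $C_K$. Both steps are possible by properness. Call the resulting parabolic 𝒫₀.

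Filter Lie 𝒫 by its intersections with the bundles $\bigoplus_{j\ge i}\mathcal E_j$. The associated graded sheaf embeds in $\bigoplus\mathcal E_i$ and has degree deg 𝒫. Its generic fibre is the limit of that of Lie 𝒫, so its saturation is Lie 𝒫₀. Thus deg 𝒫 ≤ deg 𝒫₀.

The section defining 𝒫₀ lies in $E_H\times^H(G/P_1)^\nu$. The fixed locus $(G/P_1)^\nu$ is a finite disjoint union of flag varieties H/(H ∩ P′), where P′ is a conjugate of P₁ containing a maximal torus of H. So for one such P′ we obtain a reduction $E_Q$ of $E_H$ to Q = H ∩ P′, with Lie 𝒫₀ = $E_Q(\mathfrak p')$.

The character det 𝔭′ of Q is dominant and is trivial on the centre of G. By (1), deg 𝒫₀ ≤ 0. ∎

*Proof of Theorem 2.* By (T1), choose a Levi subgroup H ⊂ G whose derived group has a simply connected cover M from the table, with the given p. We extend structure groups along M → H → G. These maps identify the root spaces of M with root spaces of G.

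(a) Take $E_L$ from Proposition 5.2, and regard its slope μ as a rational cocharacter of G. Let $P_\mu$ be the parabolic whose roots γ satisfy ⟨γ, μ⟩ ≥ 0. Its Levi subgroup $L_\mu$ is the centralizer of μ.

The group $H\cap L_\mu$ is a Levi subgroup of $L_\mu$ with the same adjoint group as L. So $E_L$ induces a semistable $(H\cap L_\mu)$-bundle. Its slope μ is central in $L_\mu$. By Lemma 6.2, the induced $L_\mu$-bundle is semistable.

The induced $P_\mu$-bundle is therefore the canonical reduction of the induced G-bundle $E_G$. The L-module V embeds in $\mathfrak g/\mathfrak p_\mu$. Hence s gives a nonzero section of $E_{P_\mu}(\mathfrak g/\mathfrak p_\mu)$, and (B) fails.

(b) Take K and E′ from Proposition 6.1. The H-bundle induced by E′ is semistable. Its slope is zero, because M has no nontrivial characters. By Lemma 6.2, the induced G-bundle on $C_K$ is semistable.

Over K̄ this bundle becomes the bundle $E_G$ of part (a), whose canonical parabolic $P_\mu$ is proper. So it is not semistable over K̄. ∎
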